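# Hyperbolic groups do not have fixed price one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Bernoulli action of every non-elementary hyperbolic group has cost strictly greater than one. The same holds for every non-elementary subgroup of a relatively hyperbolic group. Consequently, fixed price fails for every infinite hyperbolic group with property (T), for the fundamental group of every finite-volume hyperbolic 3-manifold, and for few-relator random groups with $n$ generators and at least $n-1$ relators. A lattice in a noncompact simple Lie group has fixed price one if and only if the real rank is at least two.

## 1. Introduction

The *cost* of a free probability-measure-preserving action of a countable group is the infimal average number of edges per point needed to connect its orbits [Ga]. The cost of the group is the infimum over all such actions. The group has *fixed price* if they all have the same cost. For finitely generated groups, the Bernoulli action has the largest cost [AW].

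### Previous results

Several important families are known to have cost one, through specially constructed actions:

- infinite groups with Kazhdan's property (T), by Hutchcroft and Pete [HP];
- finite-volume hyperbolic 3-manifold groups, by virtual fibering [Ag, Wi];
- free Burnside groups of large odd exponent, by Donoso-Echenique and Silva [DS1];
- few-relator random groups with $n\ge2$ generators and at least $n-1$ relators, by the same authors [DS2].

Whether these groups have fixed price one has remained open. See [AN] for 3-manifolds, and [DS1, DS2] for the other families.

Fixed price one is known for higher-rank lattices [FMW], for products of infinite groups [Kh], and under Slutsky's criterion [Sl]. In the other direction, an October 2026 preprint of OpenAI [OAI] gives the first group without fixed price. It is a specific amalgam $F_{100}*_J(J\times\mathbb Z)$, and the proof uses the splitting and random finite models of the free factor. That group is neither hyperbolic nor Kazhdan. To our knowledge, fixed price had not been decided for any non-elementary hyperbolic group of cost one.

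### New results

**Theorem 1.** *Let $G$ be a finitely generated group that is hyperbolic relative to a finite, possibly empty, family of infinite finitely generated subgroups. Let $\Gamma\le G$ be an infinite subgroup that is neither virtually cyclic nor conjugate into a peripheral subgroup. Then*
$$\operatorname{cost}\big(\Gamma\curvearrowright[0,1]^\Gamma\big)>1 .$$
*In particular, no non-elementary hyperbolic group has fixed price one.*

**Corollary 2.** *The following groups do not have fixed price.*

1. *Every infinite hyperbolic group with property (T), and every lattice in $\mathrm{Sp}(n,1)$, $n\ge2$.*
2. *The fundamental group of every finite-volume hyperbolic 3-manifold.*
3. *Asymptotically almost surely, a few-relator random group with $n\ge2$ generators and $m\ge n-1$ relators.*

*Proof.* Theorem 1 applies to all these groups. Rank-one lattices are hyperbolic relative to their cusp subgroups [Bo], and the random groups are non-elementary hyperbolic [AO].

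They also all have cost one. This is [HP] in case 1 and [DS2, Theorem A] in case 3. In case 2 the manifold virtually fibers over the circle [Ag, Wi], so $\Gamma$ has subgroups $H$ of bounded rank and unbounded finite index. Now use the inequality $\operatorname{cost}(\Gamma)-1\le(\operatorname{rank}H-1)/[\Gamma:H]$ from [Ga]. ∎

**Corollary 3.** *Let $\mathbf G$ be a connected noncompact simple Lie group with finite centre. A lattice in $\mathbf G$ has fixed price one if and only if $\mathbf G$ has real rank at least two. In rank one, the Poisson point process on $\mathbf G$ has cost greater than one. The groups $\mathrm{PSL}_2(\mathbb C)$ and $\mathrm{Sp}(n,1)$, $n\geq2$, do not have fixed price.*

*Proof.* The statement about lattices is [FMW, Theorem D] in higher rank and Theorem 1 in rank one. Inducing a free action from a lattice divides $\operatorname{cost}-1$ by the covolume [FMW, Example 2.14], and Poisson processes have maximal cost [AM, Theorem 1.2]. The remaining statements therefore follow from Theorem 1 and Corollary 2. ∎

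Thus the fixed price question has a negative answer for three of the four families above. We do not settle it for free Burnside groups, which are not relatively hyperbolic.

### Method and credit

We enlarge any set to a "hull" whose components are quasiconvex and far apart. The enlargement has linear size for finite sets (§3). An entropy argument transfers this bound to sparse factor-of-iid sets (§4). We then shorten and fold a graphing of cost near one until it has very few vertices and no two edges leave a component together (§6). Hyperbolicity forces the hull of its vertices to have density bounded below (§5), which is a contradiction.

Folding and shortening go back to Stallings [St] and Arzhantseva–Ol'shanskii [AO], with geometric versions in [KW, So]. The idea of bounding Bernoulli cost by combining shortening with a saturation procedure appears in [OAI]. Lemma 3.2 is a coarse relative of the convex hull bound of Benjamini and Eldan [BE]. Section 4 is inspired by Frączyk's theorem that sparse factor-of-iid subsets of exact groups are approximately hyperfinite [Fr], and by the entropy method of [CHV]. The proof below does not use results from these papers.

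## 2. Setting

### Geometry

Let $Z$ be the cusped graph of Groves and Manning [GM], identified with its vertex set. It is obtained from a Cayley graph of $G$ by attaching a horoball to each peripheral coset $gP$. The horoball has vertices $(h,k)$ with $h\in gP$ and *depth* $k\ge0$, where $(h,0)=h$. Vertical edges join $(h,k)$ to $(h,k+1)$. Horizontal edges join $(h,k)$ to $(h',k)$ when $0<d_P(h,h')\le2^k$. If there are no peripheral subgroups, $Z$ is the Cayley graph and every depth is $0$.

The graph $Z$ is connected, locally finite and hyperbolic [GM]. The group $G$ acts freely on its vertices, with finitely many orbits at each depth. The hypothesis on $\Gamma$ means that $\Gamma\subset Z$ has at least three limit points in $\partial Z$ [Bo].

Write $(x|y)_w=\frac12(d(w,x)+d(w,y)-d(x,y))$, so that $(x|y)_w+(x|w)_y=d(w,y)$. Fix an integer $\delta\ge1$ for which the following standard properties hold.

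- **(H1)** $(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta$.
- **(H2)** If $p\in[w,x]$, $q\in[w,y]$ and $d(w,p)=d(w,q)\le(x|y)_w$, then $d(p,q)\le\delta$. In particular, geodesic triangles are $\delta$-slim and quadrilaterals are $2\delta$-slim.
- **(H3)** $d(w,[x,y])\le(x|y)_w+\delta$.

Choose infinite sets $\Gamma_1,\Gamma_2,\Gamma_3\subset\Gamma$ converging to distinct boundary points. There is an integer $C_0$ such that
$$(g|h)_1\le C_0\qquad(g\in\Gamma_i,\ h\in\Gamma_j,\ i\ne j).\tag{1}$$
Set
$$R=100\delta,\qquad L=6R,\qquad C_1=2C_0+120\delta,\qquad D=C_1+2R+1 .$$
Let $Z_D$ be the set of vertices of depth at most $D$. It consists of finitely many $G$-orbits, so for every $s$,
$$b(s):=\sup_{z\in Z}|B(z,s)\cap Z_D|<\infty .$$

We recall the standard broken geodesic lemma.

**Lemma 2.1.** *Suppose $(z_{i-1}|z_{i+1})_{z_i}\le a$ for $0<i<n$, and $d(z_i,z_{i+1})>2a+3\delta$ for $0\le i<n$. Then $(z_i|z_k)_{z_j}\le a+2\delta$ whenever $i\le j\le k$.*

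*Proof.* We show by induction on $j>i$ that $(z_i|z_{j-1})_{z_j}>a+2\delta$. This is clear for $j=i+1$. If it holds for $j<n$, then (H1) gives $(z_i|z_{j+1})_{z_j}\le a+\delta$. Hence $(z_i|z_j)_{z_{j+1}}>a+2\delta$.

Symmetrically, $(z_k|z_{j+1})_{z_j}>a+2\delta$ for $k>j$. Now apply (H1) twice, at the base point $z_j$, along $z_{j-1},z_i,z_k,z_{j+1}$. ∎

### Random objects

We realize the Bernoulli action as $\Omega=\{\pm1\}^J$, where $J=\Gamma\times\mathbb N$, with the uniform product measure $\mathbb P$. A *random* set or graph means a $\Gamma$-equivariant Borel function of $\omega\in\Omega$.

Let $A$ be a random subset of a countable free $\Gamma$-set $S$ with fundamental domain $S_0$. Its *density* is
$$\operatorname{den}A=\sum_{s\in S_0}\mathbb P(s\in A).$$
In particular, $\mathbb P(s\in A)\le\operatorname{den}A$ for every $s\in S$. We use the mass transport principle: for two such $\Gamma$-sets and a diagonally invariant function $F\ge0$ on $S\times S'$,
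$$\sum_{s\in S_0}\sum_{s'\in S'}F(s,s')=\sum_{s'\in S'_0}\sum_{s\in S}F(s,s').$$

Graphs may have loops and multiple edges. The vertices and edges of a random graph are indexed by subsets of countable free $\Gamma$-sets, and each edge has a reference orientation. In this language, the cost of the Bernoulli action is the infimum of the edge densities of random connected graphs with vertex set $\Gamma$.

The action on $\Omega$ is essentially free, so a random graph corresponds to a locally countable Borel graph on $\Omega\times S_0$. We can therefore choose equivariantly a maximal matching [KM, Lemma 7.3] and, when degrees are finite, a maximal independent set [KST].

## 3. Hulls

For $A\subset Z_D$, let $c(A)$ consist of $A$ and all $z\in Z_D$ that lie on a geodesic between some $x,y\in A$ with
$$d(x,y)\le L,\qquad d(z,x)\ge10\delta,\qquad d(z,y)\ge10\delta .$$
We call $x,y$ *parents* of $z$. Put $\overline A=\bigcup_kc^k(A)$, so that $c(\overline A)=\overline A$.

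For $S\subset Z$, let $A=S\cap Z_D$. Define $\operatorname{Hull}(S)$ to be the union of

- the set $\overline A$;
- all vertices of depth at least $D$;
- the vertical rays $\{(h,k'):k'\ge k\}$, for $(h,k)\in\overline A$ with $k\ge D-2R$.

The hull contains $S$. The operation is equivariant and monotone, and it commutes with increasing unions. The *components* of a hull are the classes of the equivalence relation generated on it by $d(x,y)\le R$. Distinct components are more than $R$ apart.

**Lemma 3.1.** *Every geodesic with endpoints in a component $K$ of a hull lies within $30\delta$ of $K$.*

*Proof.* Let $\mathcal H=\operatorname{Hull}(S)$. We first prove a local statement:
$$x,y\in\mathcal H,\ d(x,y)\le2R\quad\Longrightarrow\quad[x,y]\text{ lies within }12\delta\text{ of }\mathcal H.\tag{2}$$

Suppose both points have depth less than $D$. They are joined to points $x_0,y_0\in\overline A$ by vertical segments in $\mathcal H$, possibly trivial, of length at most $2R$. Then $d(x_0,y_0)\le L$, so each vertex of $[x_0,y_0]$ is in $\mathcal H$ or within $10\delta$ of an endpoint. Vertical segments are geodesics, so slimness of quadrilaterals gives (2).

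Suppose instead that $x$ has depth at least $D$. A vertical segment in $\mathcal H$ of length at most $2R$ joins $y$ to a point $y_1$ of depth at least $D$. A geodesic $[x,y_1]$ has length at most $4R$. It therefore has positive depth throughout and stays in one horoball. The map $(h,k)\mapsto(h,\max\{k,D\})$ does not increase lengths, so we may take $[x,y_1]\subset\mathcal H$. Slimness of triangles gives (2).

Now let $x,y\in K$ be distinct. Among sequences $x=x_0,\dots,x_n=y$ in $K$ with steps of length at most $R$, first minimize $n$ and then minimize $\sum_i3^{d(x_i,x_{i+1})}$.

For $0<i<n$, the distance $t=d(x_{i-1},x_{i+1})$ lies in $(R,2R]$. By (2), some $u\in\mathcal H$ is within $t/2+13\delta$ of both $x_{i-1}$ and $x_{i+1}$. If either step at $x_i$ were longer than $t/2+13\delta$, replacing $x_i$ by $u$ would give an allowed sequence with a smaller sum. So both steps have length at most $t/2+13\delta$. It follows that both are longer than $37\delta$, and that $(x_{i-1}|x_{i+1})_{x_i}\le13\delta$.

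By Lemma 2.1 and (H3), each $x_i$ is within $16\delta$ of a point $x_i'\in[x,y]$, with $x_0'=x$ and $x_n'=y$. Any $p\in[x,y]$ lies between some $x_i'$ and $x_{i+1}'$, and so is within $18\delta$ of a point $q\in[x_i,x_{i+1}]$. By (2), $q$ is within $12\delta$ of a point of $\mathcal H$. That point is within $R/2+12\delta\le R$ of $x_i$ or $x_{i+1}$, so it belongs to $K$. ∎

**Lemma 3.2.** *There is $C\ge1$ such that $|\overline F|\le C|F|$ for every finite $F\subset Z_D$.*

*Proof.* Assume $F\neq\emptyset$ and fix $o\in F$. Write $|x|=d(o,x)$ and $(x|y)=(x|y)_o$. For each $f\in F$ choose a geodesic $\gamma_f$ from $o$ to $f$.

*Step 1. The set $\overline F$ is contained in*
$$H=\{z\in Z:\ (z|f)\ge|z|-2\delta\text{ for some }f\in F\}.$$

Clearly $F\subset H$. Let $z$ have parents $x,y\in H$. Since $(x|y)_z=0$, by (H1) we may assume $(x|o)_z\le\delta$. Then $(x|z)\ge|z|-\delta$ and $|x|\ge|z|+8\delta$. Choose $f\in F$ with $(x|f)\ge|x|-2\delta$. By (H1), $(z|f)\ge|z|-2\delta$.

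*Step 2. There is a set $P\supset F$ with $|P|\le(2\delta+2)|F|$ such that each point $\gamma_f(\lfloor(f|f')\rfloor)$, for $f,f'\in F$, is within $3\delta$ of $P$.*

For an integer $t\ge0$, consider the points $\gamma_f(t)$ arising from pairs $f\ne f'$ with $\lfloor(f|f')\rfloor=t$. Choose a maximal subset $P_t$ with pairwise distances greater than $3\delta$. Let $(f_i,f_i')$ be pairs representing its points. By (H2), elements of different pairs have Gromov product less than $t$. In particular the pairs are disjoint, since their elements have norm at least $t$.

Let $N(s)$ be the largest size of a subset of $F$ whose distinct elements have Gromov products less than $s$. This function is nondecreasing and bounded by $|F|$. Take a set $Q$ realizing $N(t-2\delta)$. For each $i$, at most one $q\in Q$ satisfies $\max\{(q|f_i),(q|f_i')\}\ge t$, because two such elements would have product at least $t-2\delta$ by (H1).

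Remove these elements from $Q$ and insert all the $f_i$ and $f_i'$. Distinct elements of the resulting set have products less than $t+1$. Hence
$$N(t+1)\ge N(t-2\delta)+|P_t| .$$
Summing over $t$ gives $\sum_t|P_t|\le(2\delta+1)|F|$. Take $P=F\cup\bigcup_tP_t$.

*Step 3. With $M=2L+8\delta$, the set $\overline F$ lies within $M+13\delta$ of $P$.*

Let $w\in H$ satisfy $d(w,P)>M+13\delta$, and choose $f$ with $(w|f)\ge|w|-2\delta$. We first show that $H$ looks like a line near $w$.

Let $x\in H\cap B(w,M)$, and choose $f'$ with $(x|f')\ge|x|-2\delta$. Applying (H1) along $f,w,x,f'$ gives $(f|f')\ge|w|-M-4\delta$.

Suppose that also $(f|f')\le|w|+M$. Then $p=\gamma_f(\lfloor(f|f')\rfloor)$ satisfies
$$\big||p|-|w|\big|\le M+4\delta,\qquad(p|w)\ge\min\{|p|,|w|\}-3\delta .$$
So $d(p,w)\le M+10\delta$, which contradicts Step 2 and the choice of $w$.

Therefore $(f|f')>|w|+M\ge|x|$, and so $(x|f)\ge|x|-3\delta$. One more use of (H1) gives
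$$d(x,y)\le\big||x|-|y|\big|+8\delta\qquad\text{for all }x,y\in H\cap B(w,M).\tag{3}$$

Let $I$ be the interval $[|w|-L,|w|+L]$, and put $W=\{x\in H\cap B(w,M):|x|\in I\}$. This set contains $w$ and misses $F$. By (3) it lies in $B(w,L+8\delta)$.

Suppose $W$ meets $\overline F$, and take $z\in W\cap c^k(F)$ with $k$ minimal. It has parents $x,y$ in $H\cap B(w,M)$ that are not in $W$. Since $d(x,y)\le L$, the numbers $|x|$ and $|y|$ lie on the same side of $I$. We may thus assume that $|x|$ is between $|z|$ and $|y|$. By (3),
$$d(z,y)\ge\big||x|-|y|\big|\ge d(x,y)-8\delta .$$
But $d(z,y)=d(x,y)-d(x,z)\le d(x,y)-10\delta$. This contradiction shows that $w\notin\overline F$.

The lemma follows with $C=(2\delta+2)\,b(M+13\delta)$. ∎

## 4. Sparse random sets have sparse closures

This section contains the only essential use of the Bernoulli property. To a rare event we attach a probability vector on the coordinates, recording which of them are responsible for it. When two rare events occur together, their vectors nearly agree on average.

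Fix a linear order on $J$. A *cylinder* is an event depending on finitely many coordinates. For a nonempty cylinder $E$ and $\omega\in E$, put
$$v^E_j(\omega)=\mathbb E\big[\omega_j\ \big|\ E,\ (\omega_i)_{i<j}\big].$$
This vanishes unless $E$ depends on $j$. Multiplying conditional probabilities gives
$$\prod_j(1+v_j^E\omega_j)=1/\mathbb P(E)\qquad\text{on }E.\tag{4}$$
If $\mathbb P(E)<1$, it follows that $v^E\ne0$ on $E$. We then define a probability vector on $J$ by $m^E_j=(v_j^E)^2/\|v^E\|_2^2$.

**Lemma 4.1.** *If $E,E'$ are cylinders of probability at most $\beta\le1/e$, then*
$$\int_{E\cap E'}\|m^E-m^{E'}\|_1\,d\mathbb P\le\frac{24\,(\mathbb P(E)+\mathbb P(E'))}{\sqrt{\log(1/\beta)}} .$$

*Proof.* We may assume that $Q=E\cap E'$ is nonempty. Put $p=\mathbb P(E)$, $q=\mathbb P(Q)$ and $\lambda=\log(1/p)\ge1$. All computations involve finitely many coordinates.

The relative entropy of $\mathbb P(\cdot|Q)$ with respect to $\mathbb P(\cdot|E)$ is $\log(p/q)$. By Pinsker's inequality, two laws on $\{\pm1\}$ with means $a,a'$ have relative entropy at least $(a-a')^2/2$. The chain rule therefore gives
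$$\mathbb E\big[\|v^Q-v^E\|_2^2\ \big|\ Q\big]\le2\log(p/q).\tag{5}$$
The same argument for $E\subset\Omega$ gives $\mathbb E[\|v^E\|_2^2\mid E]\le2\lambda$.

Conditionally on $E$, the variable $\xi=\sum_jv_j^E(\omega_j-v_j^E)$ is a sum of martingale differences, with second moment at most $2\lambda$. By (4), $\lambda\le\sum_jv_j^E\omega_j=\|v^E\|_2^2+\xi$. Chebyshev's inequality yields
$$\mathbb P\big(E\cap\{\|v^E\|_2^2<\lambda/2\}\big)\le8p/\lambda.\tag{6}$$

By Cauchy–Schwarz,
$$\|m^E-m^Q\|_1\le2\left\|\frac{v^E}{\|v^E\|_2}-\frac{v^Q}{\|v^Q\|_2}\right\|_2\le\frac{4\|v^E-v^Q\|_2}{\|v^E\|_2}.$$
Use this outside the event in (6), and use the trivial bound $2$ on that event. With (5), we obtain
$$\int_Q\|m^E-m^Q\|_1\,d\mathbb P\le\frac{16p}{\lambda}+\frac{8q\sqrt{\log(p/q)}}{\sqrt\lambda}\le\frac{24p}{\sqrt\lambda}.$$
Adding the corresponding inequality for $E'$ proves the lemma. ∎

**Proposition 4.2.** *There is $\alpha>0$ such that every random set $A\subset Z_D$ with $\operatorname{den}A<\alpha$ satisfies $\operatorname{den}\overline A\le2C\operatorname{den}A$.*

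*Proof.* Put $b=b(L)$. Choose $0<\beta_0\le1/e$ with $48Cb/\sqrt{\log(1/\beta_0)}\le1/2$, and set $\alpha=\beta_0/(2Cb)$.

Whether $z\in c(A)$ depends only on $A\cap B(z,L)$. By mass transport,
$$\operatorname{den}\big(c(A)\triangle c(A')\big)\le b\operatorname{den}(A\triangle A'),\qquad\operatorname{den}c(A)\le b\operatorname{den}A.\tag{7}$$

It suffices to prove $\operatorname{den}c^k(A)\le2C\operatorname{den}A$ for each $k$. By (7) and approximation, we may assume that $A$ is *local*: it lies in finitely many $\Gamma$-orbits, and each event $\{z\in A\}$ is a cylinder. Then $Y=c^k(A)$ is also local.

We argue by induction on $k$, the case $k=0$ being trivial. By the inductive hypothesis and (7), $\beta:=\operatorname{den}Y\le\beta_0$.

For a finite set $W\subset Y$, let $\partial W$ be the set of points of $W$ within distance $L$ of $Y\setminus W$. A point of $W\setminus(A\cup\partial W)$ has two parents that were generated earlier, and both lie in $W$. Hence $W\subset\overline{(W\cap A)\cup\partial W}$. Lemma 3.2 gives
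$$|W|\le C|W\cap A|+C|\partial W|.\tag{8}$$

Order $J$ using auxiliary iid uniform labels, independent of $\omega$. The joint law of $\omega$ and the order is $\Gamma$-invariant. For $z\in Y$ put
$$\phi_j(z)=m_j^{\{z\in Y\}}(\omega),\qquad\text{so that}\quad\sum_j\phi_j(z)=1.$$
Each $\phi_j$ has finite support, because only finitely many of the events $\{z\in Y\}$ depend on the coordinate $j$. Apply (8) to $W=\{\phi_j>s\}$ and integrate over $s>0$:
$$\sum_{z\in Y}\phi_j(z)\le C\sum_{z\in A}\phi_j(z)+C\sum_{\substack{z,z'\in Y\\ d(z,z')\le L}}|\phi_j(z)-\phi_j(z')| .$$

Sum over $j\in\{1\}\times\mathbb N$ and take expectations. By mass transport, we may instead sum over all $j\in J$ and restrict $z$ to a fundamental domain. Lemma 4.1, applied for each fixed order, then gives
$$\beta\le C\operatorname{den}A+\frac{48Cb}{\sqrt{\log(1/\beta_0)}}\,\beta\le C\operatorname{den}A+\frac\beta2 .$$
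This completes the induction. ∎

## 5. Networks without folds

This section is deterministic. A *network* is a graph $(\mathsf V,\mathsf E)$ with a *position* map $\pi:\mathsf V\to Z$, not necessarily injective. The *length* of an edge is the distance between the positions of its ends.

Fix a $G$-equivariant choice of geodesic for each ordered pair of points of $Z$. Using its reference orientation, each edge $e$ receives a geodesic. The reversed edge $\bar e$ receives the reversed geodesic.

The hull of a network is $\operatorname{Hull}(\pi\mathsf V)$. An edge is *internal* if the positions of its ends lie in the same component of the hull, and *external* otherwise.

Let $e$ be an oriented external edge from a component $K$ to a component $K'$. Its *gate* $g(e)$ is the first point of its geodesic at distance $40\delta$ from $K$. Since $d(K,K')>100\delta$, the gate exists, it precedes $g(\bar e)$ on the geodesic, and
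$$d(g(e),g(\bar e))>20\delta .$$

A *fold* is a pair $(e,e')$ of oriented external edges, distinct as unoriented edges, such that

- their initial vertices are joined by a possibly empty path of internal edges, and
- $d(g(e),g(e'))\le10\delta$.

**Lemma 5.1.** *In a network without folds, let $u_1,u_2,u_3$ be vertices in one connected component of the graph, with positions $x_1,x_2,x_3$. If $o\in Z$ satisfies $(x_i|x_j)_o\le C_0$ for all $i\ne j$, then $o$ is within $C_1$ of the hull.*

*Proof.* Consider a simple path from a vertex $u$ to a vertex $u'$, with external edges $e_1,\dots,e_k$ in order, where $k\ge1$. We claim that the sequence
$$\pi u,\ g(e_1),\ g(\bar e_1),\ \dots,\ g(e_k),\ g(\bar e_k),\ \pi u'\tag{9}$$
satisfies the hypotheses of Lemma 2.1 with $a=2\delta$.

Consecutive terms are more than $10\delta$ apart. For $g(\bar e_i)$ and $g(e_{i+1})$ this holds because there are no folds. For the other pairs it follows from the definition of gates.

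An interior term is a gate $p=g(e)$, where $e$ starts at a position $x$ in some component $K$ of the hull. One neighbour of $p$ in (9) is $q=g(\bar e)$. The other neighbour $p'$ is within $40\delta$ of some $z\in K$. Since $d(p,z)\ge40\delta\ge d(p',z)$, we have
$$(z|p')_p\ge\tfrac12d(p,p')>5\delta .$$
By Lemma 3.1 and (H3), $(x|z)_p\ge40\delta-30\delta-\delta=9\delta$. Also $(x|q)_p=0$. Applying (H1) along $x,z,p',q$ gives $(p'|q)_p\le2\delta$, which proves the claim.

Now take a subtree of the network containing $u_1,u_2,u_3$, and let $u_0$ be their median in it. Let $K$ be the component of the hull containing $\pi u_0$. Let $p_i$ be the gate of the first external edge on the tree path from $u_0$ to $u_i$. If there is no such edge, put $p_i=x_i$. In either case $d(p_i,K)\le40\delta$.

For $i\ne j$, the points $x_i,p_i,p_j,x_j$ occur in this order in the sequence (9) of the tree path from $u_i$ to $u_j$. Two applications of the conclusion of Lemma 2.1 give
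$$d(x_i,x_j)\ge d(x_i,p_i)+d(p_j,x_j)-16\delta.\tag{10}$$
If that path has no external edges, (10) is trivial.

Put $s=d(o,K)$ and suppose $s>C_1$. By Lemma 3.1 and (H3), any two points of $K$ have Gromov product at least $s-31\delta$ at $o$. Hence
$$(p_i|p_j)_o\ge s-111\delta>C_0+2\delta .$$
By (H1) along $x_i,p_i,p_j,x_j$, at most one index $i$ can have $(x_i|p_i)_o>C_0+2\delta$. After relabelling, we therefore have, for $i=1,2$,
$$d(x_i,p_i)\ge d(x_i,o)+(s-40\delta)-2C_0-4\delta .$$
Insert this into (10) and use $d(x_1,x_2)\le d(x_1,o)+d(o,x_2)$. The result is $s\le2C_0+52\delta<C_1$, a contradiction. ∎

## 6. Proof of Theorem 1

Choose $\varepsilon\in(0,1)$ such that
$$12\varepsilon<\alpha,\qquad24\,C\,b(C_1)\,\varepsilon<\tfrac12 .$$
Suppose that the Bernoulli action has cost less than $1+\varepsilon$. We derive a contradiction.

Let $T\subset\Gamma$ be a random set containing each element independently with probability $\varepsilon$. Its elements are called *terminals*. Almost surely, $T$ meets each of $\Gamma_1,\Gamma_2,\Gamma_3$.

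For a random network, define
$$\Phi=\operatorname{den}\mathsf V+\operatorname{len}\mathsf E,$$
where $\operatorname{len}\mathsf E$ is the edge density with each edge weighted by its length. Call the network *admissible* if the following hold.

- **(N1)** Each terminal is a vertex positioned at itself, and each connected component of the graph contains a terminal.
- **(N2)** With probability at least $1/2$, some connected component contains a terminal from each of $\Gamma_1,\Gamma_2,\Gamma_3$.
- **(N3)** $\Phi<\infty$ and $\operatorname{den}\mathsf E<\operatorname{den}\mathsf V+\varepsilon$.

**Step 1: admissible networks exist.** Take a random connected graph on $\Gamma$ with edge density less than $1+\varepsilon$. Keep only the edges of length at most $n$, and then only the connected components that meet $T$. Condition (N1) holds, and $\Phi$ is finite. As $n\to\infty$, both the vertex density and the probability in (N2) tend to $1$. So this network is admissible for large $n$.

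Let $\Phi_*$ be the infimum of $\Phi$ over admissible networks. Fix an admissible network $\mathcal N_0=(\mathsf V_0,\mathsf E_0)$ with $\Phi(\mathcal N_0)<\Phi_*+\varepsilon$.

**Step 2: $\mathcal N_0$ has few vertices.** Let $U$ be the set of non-terminal vertices of degree at most two. By (N1), each has degree one or two and carries no loop. Choose equivariantly a maximal independent subset $U'\subset U$. Then $\operatorname{den}U'\ge\frac13\operatorname{den}U$.

Delete each vertex of $U'$. If it has degree one, delete its edge. If it has degree two, replace its two edges by a single edge joining their other ends. This preserves connections between the remaining vertices and preserves $\operatorname{den}\mathsf E-\operatorname{den}\mathsf V$. By the triangle inequality, it lowers $\Phi$ by at least $\operatorname{den}U'$.

The new network is admissible, so $\operatorname{den}U<3\varepsilon$. Counting degrees gives
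$$2\operatorname{den}\mathsf E_0\ge3\operatorname{den}\mathsf V_0-2\operatorname{den}U-3\operatorname{den}T .$$
Together with (N3), this yields $\operatorname{den}\mathsf V_0<11\varepsilon$.

**Step 3: folding.** To *perform* a fold $(e,e')$, do the following.

1. Create a new vertex $u$ at the position $g(e)$.
2. Add an edge from the initial vertex of $e$ to $u$.
3. Move the initial ends of both $e$ and $e'$ to $u$.

The edge $e$ becomes shorter by exactly the length of the added edge, which is at least $40\delta$. The edge $e'$ becomes shorter by at least $40\delta-10\delta$. So the operation adds one vertex and one edge, and lowers the total length by at least $30\delta$.

Given $\mathcal N_k$, choose equivariantly a maximal family of folds, no two of which share an unoriented edge. Perform them simultaneously to obtain $\mathcal N_{k+1}$.

Vertices are never removed or repositioned, so the hulls increase. An internal edge therefore stays internal and is never changed. Each added edge is internal in $\mathcal N_{k+1}$, because $g(e)$ is within $40\delta\le R$ of the component where $e$ started. By the definition of a fold, we obtain:

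> (∗) Whenever an end of an edge moves, its old and new vertices are joined by a path of internal edges that never changes afterwards.

In particular, connected vertices stay connected, and every $\mathcal N_k$ is admissible. At each stage, $\Phi$ drops by at least the density of the folds performed. Since $\Phi\ge\Phi_*$ throughout, the total density of all folds is less than $\varepsilon$. Hence $\mathsf V_\infty=\bigcup_k\mathsf V_k$ satisfies
$$\operatorname{den}\mathsf V_\infty<12\varepsilon.\tag{11}$$

**Step 4: the limit network.** Each change to an edge strictly decreases its length, which is a nonnegative integer. So every edge eventually stabilizes, and there is a limit network $\mathcal N_\infty$ on $\mathsf V_\infty$. By (∗), the original ends of each edge of $\mathcal N_0$ are connected in $\mathcal N_\infty$. Thus $\mathcal N_\infty$ satisfies (N2).

We claim that $\mathcal N_\infty$ has no folds. Its hull is the increasing union of the hulls of the $\mathcal N_k$, and the same is true of the hull component containing any given point. Suppose $(e,e')$ is a fold of $\mathcal N_\infty$. For all large $k$:

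- the edges $e,e'$ have stabilized and are external in $\mathcal N_k$;
- the finite internal path joining their initial vertices is present and internal in $\mathcal N_k$;
- their gates in $\mathcal N_k$ equal their gates in $\mathcal N_\infty$, since distances from finitely many points to an increasing sequence of sets stabilize.

So $(e,e')$ is a fold of $\mathcal N_k$, although neither edge takes part in a fold performed at that stage. This contradicts maximality and proves the claim.

**Step 5: conclusion.** By (N2), (1) and Lemma 5.1, the hull of $\mathcal N_\infty$ meets $B(1,C_1)$ with probability at least $1/2$.

Put $A=\pi(\mathsf V_\infty)\cap Z_D$. Points of $B(1,C_1)$ have depth less than $D-2R$, so such a point belongs to the hull only if it belongs to $\overline A$. By (11), $\operatorname{den}A<12\varepsilon<\alpha$. Proposition 4.2 now gives
$$\frac12\le\mathbb P\big(\overline A\cap B(1,C_1)\ne\emptyset\big)\le b(C_1)\operatorname{den}\overline A\le24\,C\,b(C_1)\,\varepsilon<\frac12 .$$
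This contradiction shows that the Bernoulli action of $\Gamma$ has cost at least $1+\varepsilon$. ∎
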